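\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}[lem]{Corollary}
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{qtn}{Question}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{defidis}[lem]{Definition and Discussion}
\newtheorem{probl}[lem]{Problem}
\newtheorem*{nota}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Nuclear algebras and wild intervals]{Nuclear $C^*$-algebras without locally finite nuclear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a separable nuclear $C^*$-algebra need not have locally finite nuclear dimension. The counterexamples include: (a) the $C^*$-algebra of a finitely generated, torsion-free solvable group; (b) R\o rdam's simple algebra with a finite and an infinite projection. The obstruction is a proper interval, a multiple of which fills the whole monoid, in a form that finitely many elements can certify. To exclude it, we show that in an algebra of locally finite nuclear dimension a properly infinite projection is dominated by every positive element whose closed ideal contains it. In particular, simple algebras of this kind are stably finite or purely infinite.
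\end{abstract}

\maketitle

\section*{Introduction}

Nuclear dimension, introduced by Winter and Zacharias in~\cite{WZ}, is a covering dimension for nuclear $C^*$-algebras. Its finiteness is a strong condition, which fails for instance in Villadsen's algebras~\cite{Vill}. The local version is far weaker. An algebra $A$ has \emph{locally finite nuclear dimension} if, for every finite $\mathcal F\subset A$ and $\ep>0$, there is a subalgebra of finite nuclear dimension at distance less than $\ep$ from each element of $\mathcal F$. All approximately subhomogeneous algebras have this property~\cite{NW}, Villadsen's among them. It is the approximation hypothesis in Winter's $\mathcal Z$-stability theorem~\cite{Win} and in later results of that type~\cite{RT},~\cite{Thi}. The hypothesis has recently been removed from Winter's theorem~\cite{OAI}, but this does not decide whether it excludes anything. The following question has accompanied the notion since its introduction and, as far as we know, has remained open.

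\begin{qtn}\label{question}
Does every separable nuclear $C^*$-algebra have locally finite nuclear dimension?
\end{qtn}

We answer it in the negative. The difficulty is that the dimension of the approximating subalgebra may grow arbitrarily with $\mathcal F$. A counterexample therefore needs a phenomenon that is recorded by one finite set and is impossible in every finite dimension.

The phenomenon we use resembles one in the work of Ortus, Pardo and Perera on wild intervals~\cite{OPP}. They construct ordered groups $G$ with an interval $D$ such that $tD\neq G^+$ for $t<q$, while $qD=G^+$. The interval is built one generator at a time, so that a chosen element is omitted at every step although the $q$-th multiples exhaust the cone. They also explain how such an interval would give a multiplier projection whose $q$-th multiple is infinite. As it stands, the equality $qD=G^+$ consists of infinitely many inequalities, and a subalgebra need only see a few of them. Our interval is self-similar, so that all the corresponding inequalities follow from finitely many relations. The relations then pass to every good approximating subalgebra, and the omitted element remains omitted there.

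In Section~1 we construct the interval, with generators indexed by a free monoid inside an amenable group $\Gamma$. In Section~2 we represent it by a projection over a quotient of $C^*(\Z^3\wr\Gamma)$. The Euler class argument used there is due to Villadsen~\cite{Vill} and R\o rdam~\cite{Ror1},~\cite{Ror2}. Line bundles over shift spaces appear in~\cite{GK}, and paradoxical subsets of amenable groups are used to produce infinite projections in~\cite{KMR}.

Sections~3 and~4 contain the main technical result: \emph{if a unital algebra has finite nuclear dimension and no finite-dimensional representations, then the hereditary subalgebra of any full positive element contains arbitrarily many orthogonal full elements}. The closest earlier work is that of Robert and Tikuisis~\cite{RT}, whose divisibility theorems exclude elementary subquotients and simple purely infinite quotients. We can exclude neither, since we have no control over the ideals of an approximating subalgebra and its simple quotients will be infinite. Section~3 adapts the method of~\cite{Win} and~\cite{RT} for producing almost central elements, and absorbs the elementary subquotients into an error term. Section~4 averages these elements as in mean-field theory (see~\cite{RW},~\cite{Oga}). The non-simple regularity problem is developing quickly, and these two sections may overlap with recent work on it; no such work is used.

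In Section~5 we combine the above with Robert's comparison theorem. We obtain that \emph{$C^*(\Z^3\wr\Gamma)$ does not have locally finite nuclear dimension}, and that \emph{a simple algebra with locally finite nuclear dimension is stably finite or purely infinite}. The latter makes R\o rdam's algebra~\cite{Ror2} a simple counterexample to Question~\ref{question}. Section~6 discusses what remains open.

We close this introduction with our conventions. All $C^*$-algebras are separable, apart from auxiliary biduals, sequence algebras and algebras of operators. We write $\precsim$ for Cuntz subequivalence, $k\cdot a$ for the direct sum of $k$ copies of $a$, and $\her(a)=\overline{aAa}$. Recall that $(b-\ep)_+\precsim a$ whenever $\|a-b\|<\ep$. A non-zero projection $p$ is \emph{properly infinite} if $2\cdot p\precsim p$. A positive element $a$ of a unital algebra is \emph{full} if it is non-zero in every simple quotient. In that case $(a-\ep)_+$ is full for small $\ep$, and $1\precsim k\cdot a$ for some $k$. An element $z$ is \emph{square-zero} if $z^2=0$. An \emph{interval} in an abelian monoid, with its algebraic pre-order, is a non-empty, upward directed, hereditary subset.

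We have $\dn A\leq n$ if the identity of $A$ is a point-norm limit of maps $\sum_{j=0}^n\varphi_j\psi_j$, where $\psi_j\colon A\to F_j$ and $\varphi_j\colon F_j\to A$ are completely positive contractions, $F_j$ is finite-dimensional, and $\varphi_j$ has order zero. We use the following results.
\begin{itemize}
\item[(N1)] \cite[Section~2]{WZ} The condition $\dn\leq n$ passes to quotients, hereditary subalgebras, matrix algebras, finite direct sums and unitizations. Consequently, locally finite nuclear dimension passes to quotients, matrix algebras and corners. (For a corner $pAp$, first conjugate the approximating subalgebra by a unitary close to $1$ so that it contains $p$.)
\item[(N2)] \cite{WZ0} A completely positive order zero contraction $\varphi\colon F\to A$ has the form $\varphi=h\pi$, where $h=\varphi(1)$ and $\pi\colon F\to A^{**}$ is a $*$-homomorphism commuting with $h$. Moreover, $f(h)\pi(F)\subseteq A$ for all $f$ in $C_0((0,1])$.
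\item[(N3)] \cite{Rob} Let $\dn A\leq n$ and let $x,y_0,\dots,y_n\in A_+$. If for each $j$ there is $k$ with $(k+1)\cdot x\precsim k\cdot y_j$, then $x\precsim y_0\oplus\dots\oplus y_n$.
\end{itemize}

\section{Intervals over a product of tori}

This section provides our building block. It is an interval of vector bundles with the arithmetic of those in~\cite[Sections~2 and~3]{OPP}. The index set of its generators contains two disjoint translates of itself.

\begin{defi}\label{block}
Let $\Gamma$ be a countable amenable group containing elements $\sigma,\tau$ that freely generate a submonoid $S$. For example, take the Baumslag--Solitar group $BS(1,2)$, generated by the maps $t\mapsto 2t$ and $t\mapsto 2t+1$ of the real line.

Put $Z=(\T^2)^\Gamma$, with coordinate maps $\mathrm{pr}_\gamma$. Let $V$ be the monoid of isomorphism classes of complex vector bundles over $Z$. Fix a line bundle $\mathcal L$ over $\T^2$ whose first Chern class $y$ generates $H^2(\T^2;\Z)$.

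Given $q\geq 2$, choose a set $I\subset S$ consisting of $q-1$ words of the same length. The sets $I\gamma$, for $\gamma$ in $S$, are then pairwise disjoint. Enumerate $S=\{\gamma_1,\gamma_2,\dots\}$ and put
\[
\mathcal L_\gamma=\bigotimes_{\iota\in I}\mathrm{pr}_{\iota\gamma}^*\mathcal L\,,\qquad
E_N=\mathcal L_{\gamma_1}\oplus\dots\oplus\mathcal L_{\gamma_N}\,.
\]
Define $D=\{x\in V\mid x\leq [E_N]\text{ for some }N\}$.
\end{defi}

\begin{lem}\label{interval}
If $1\leq t<q$, then no bundle $t\cdot E_N$ has a nowhere vanishing section, and so $tD\neq V$. Each $q\cdot\mathcal L_\gamma$ contains a trivial line bundle, and $qD=V$.
\end{lem}
\begin{proof}
Restrict $t\cdot E_N$ to the torus obtained by fixing all coordinates outside $I\gamma_1\cup\dots\cup I\gamma_N$. Its Euler class there is
\[
\prod_{j=1}^N\Big(\sum_{\iota\in I}\mathrm{pr}_{\iota\gamma_j}^*y\Big)^t\,.
\]
Each factor is non-zero, because $t\leq|I|$. Different factors involve disjoint sets of coordinates, so the product is non-zero by the K\"unneth formula. Hence the trivial line bundle does not belong to $tD$.

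The bundle $q\cdot\mathcal L_\gamma$ has real rank $2q$ and is pulled back from a torus of dimension $2q-2$. It therefore has a nowhere vanishing section. Thus $q\cdot E_N$ contains a trivial bundle of rank $N$. As every bundle over $Z$ is a summand of a trivial one, we get $qD=V$.
\end{proof}

\section{A wild projection}

We now represent $D$ by a projection over a nuclear algebra. Translation by $\sigma$ and $\tau$ will reduce the equality $qD=V$ to finitely many relations.

\begin{defidis}\label{cons}
Keep the notation of Definition~\ref{block}. Let $\Delta=\Z^3\wr\Gamma$ be the restricted wreath product. This group is amenable, so $C^*(\Delta)$ is nuclear. The Fourier transform identifies $C^*(\Delta)$ with $C(X)\rtimes\Gamma$, where $X=(\T^2\times\T)^\Gamma$ and $(\gamma x)_\delta=x_{\delta\gamma}$. Denote the canonical unitaries by $u_g$, for $g$ in $\Gamma$.

We use the last circle to mark the set $S$. For $z$ in $Z$, define $x(z)$ in $X$ by
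\[
x(z)_\gamma=(z_\gamma,1)\ \text{ if }\gamma\in S\,,\qquad
x(z)_\gamma=(z_\gamma,-1)\ \text{ if }\gamma\notin S\,.
\]
On the Hilbert $C(Z)$-module $\mathcal H=\ell^2(\Gamma,C(Z))$, the formulas
\[
(\Pi(f)\xi)(\gamma)(z)=f(\gamma x(z))\,\xi(\gamma)(z)\,,\qquad
(\Pi(u_g)\xi)(\gamma)=\xi(g^{-1}\gamma)
\]
define a covariant representation, and hence a representation $\Pi$ of $C^*(\Delta)$. Put $W=\Pi(C^*(\Delta))$.
\end{defidis}

\begin{prop}\label{wild}
There is a properly infinite projection $p$ in $W$ with the following property. For every $q\geq2$, some matrix algebra over $W$ contains a projection $e$ such that:
\begin{enumerate}
\item $p\precsim q\cdot e$;
\item $p\not\precsim t\cdot e$ whenever $1\leq t<q$.
\end{enumerate}
\end{prop}
\begin{proof}
For $x$ in $X$, let $w(x)\in\T$ be the last component of the coordinate of $x$ at the identity of $\Gamma$. Put $p=\Pi((1+\operatorname{Re}w)/2)$. This is the projection onto $\ell^2(S,C(Z))$. Since $\sigma S$ and $\tau S$ are disjoint subsets of $S$, the elements $\Pi(u_\sigma)p$ and $\Pi(u_\tau)p$ are isometries of $pWp$ with orthogonal ranges. Hence $p$ is properly infinite.

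Let $e_0$ in $M_r(C(X))$ represent the line bundle over $X$ obtained by pulling back $\mathcal L$ along the $\T^2$-components of the coordinates in $I$ and taking the tensor product. Set $e=\Pi(e_0)(p\otimes 1_r)$. This is a projection, because $p$ commutes with $\Pi(C(X))$. Its range is the Hilbert module sum of the section modules of the bundles $\mathcal L_\gamma$, for $\gamma$ in $S$.

The dimension count in Lemma~\ref{interval} gives a column $v$ over $C(X)$ with $v^*v=1$ and $vv^*\leq q\cdot e_0$. Then $\Pi(v)p$ witnesses (1).

Suppose that $p\precsim t\cdot e$. The module $p\mathcal H$ contains a vector of inner product $1$, so the range of $t\cdot e$ contains one as well, say $\xi$. The series defining $\langle\xi,\xi\rangle$ converges in norm. A long enough truncation of $\xi$ is therefore a nowhere vanishing section of some $t\cdot E_N$. By Lemma~\ref{interval}, we have $t\geq q$.
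\end{proof}

\section{Almost central elements}

We turn to algebras of finite nuclear dimension. The aim of this section is Proposition~\ref{onestep}. It produces a fixed number of almost central, almost square-zero elements that are jointly bounded below, up to a controlled error. We start with a well-known consequence of Arveson's Radon--Nikodym theorem.

\begin{lem}\label{RN}
Let $R$ be unital, and let $\Lambda_\nu,\Lambda'_\nu\colon R\to R$ be sequences of completely positive maps such that $\Lambda_\nu(b)+\Lambda'_\nu(b)\to b$ for all $b$. Then, for all $b$ in $R$,
\[
\|\Lambda_\nu(b)-\Lambda_\nu(1)b\|\to0\quad\text{and}\quad\|\Lambda_\nu(b)-b\Lambda_\nu(1)\|\to0\,.
\]
\end{lem}
\begin{proof}
The sequences are bounded. They induce completely positive maps $\Lambda$ and $\Lambda'$ from $R$ into $R_\infty=\ell^\infty(R)/c_0(R)$, whose sum is the inclusion. Represent $R_\infty$ faithfully and unitally. By~\cite[Theorem~1.4.2]{Arv}, a completely positive map dominated by a unital representation is the product of that representation with an element of its commutant. Hence $\Lambda(b)=\Lambda(1)b=b\Lambda(1)$.
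\end{proof}

\begin{nota}
We write $J(R)$ for the closed ideal of $R$ generated by all commutators.
\end{nota}

The next lemma is a variant of the fact, from~\cite[Section~3]{WZ}, that small matrix blocks can be discarded in the absence of small representations.

\begin{lem}\label{cover}
Let $R$ be unital with $\dn R\leq n$. Let $a$ be a positive contraction in $J(R)$, and let $\eta>0$. Then there are $2(n+1)$ square-zero contractions $x_i$ in $R$ such that $\sum_i(x_i^*x_i+x_ix_i^*)\geq a-\eta$.
\end{lem}
\begin{proof}
Take a sequence of approximations $\sum_j\varphi_{j,\nu}\psi_{j,\nu}$ of the identity. Write $F_{j,\nu}=F'_{j,\nu}\oplus F''_{j,\nu}$, where $F'_{j,\nu}$ is the sum of the one-dimensional blocks.

Fix $j$, and let $\Lambda_\nu$ be the summand of $\varphi_{j,\nu}\psi_{j,\nu}$ that factors through $F'_{j,\nu}$. The elements in the range of $\Lambda_\nu$ commute with each other, since $\varphi_{j,\nu}$ has order zero. By Lemma~\ref{RN}, the induced map into $R_\infty$ has the form $b\mapsto Tb$, with $T$ positive and commuting with $R$. Thus $T^2[b,b']=0$ for all $b,b'$ in $R$, and so $TJ(R)=0$. It follows that $\Lambda_\nu(a)\to0$. For a large $\nu$, which we drop from the notation, we therefore have
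\[
a-\eta\leq\sum_{j=0}^n\varphi_j(1_{F''_j})\,.
\]

For $r\geq2$, the partial isometries $v_1=\sum_{l\leq r/2}e_{2l-1,2l}$ and $v_2=e_{r-1,r}$ of $M_r$ are square-zero and satisfy $\sum_i(v_i^*v_i+v_iv_i^*)\geq1$. Summing over the blocks gives two such elements in each $F''_j$. Write $\varphi_j=h\pi$ as in (N2). For each of these elements $v$, put $x=h^{1/2}\pi(v)$. Then $x^2=0$, $x^*x=\varphi_j(v^*v)$ and $xx^*=\varphi_j(vv^*)$, which proves the lemma.
\end{proof}

\begin{lem}\label{commutant}
Let $C$ be unital, with $\dn C\leq n$ and no finite-dimensional representations. Let $\varphi\colon F\to C$ be a completely positive order zero contraction, with $F$ finite-dimensional, and let $\eta>0$. There are unital subalgebras $R_0,R_1$ of $C$ and positive elements $r_i\in R_i$ such that:
\begin{enumerate}
\item $r_0+r_1=\varphi(1)$;
\item $\|[x,\varphi(y)]\|\leq\eta\|x\|\|y\|$ for $x$ in $R_i$ and $y$ in $F$;
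\item $\dn R_i\leq n$;
\item $r_i\in J(R_i)+\gm$ for every maximal ideal $\gm$ of $C$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\varphi=h\pi$, and choose an integer $N\geq2/\eta$. For $0\leq k\leq N$, put $f_k(t)=t\max\{0,1-|Nt-k|\}$, so that $\sum_kf_k(h)=h$. Let $P_k\in C^{**}$ be the spectral projection of $h$ for the open interval $((k-1)/N,(k+1)/N)$.

Let $(e^w_{st})$ be matrix units for the blocks of $F$, indexed by $w$. Put $g_{k,w}=f_k(h)\pi(e^w_{11})$ and $H_{k,w}=\her(g_{k,w})$, and define
\[
\theta_{k,w}(x)=\sum_s\pi(e^w_{s1})\,x\,\pi(e^w_{1s})\qquad(x\in H_{k,w})\,.
\]
This is an injective $*$-homomorphism, and its range commutes with $\pi(F)$. We have $x=\lim_l g_{k,w}^{1/l}xg_{k,w}^{1/l}$, and $\pi(e^w_{s1})g_{k,w}^{1/l}\in C$ by (N2). Hence $\theta_{k,w}$ takes values in $C$, and it maps $H_{k,w}\cap\gm$ into $\gm$ for every closed ideal $\gm$.

The range of $\theta_{k,w}$ is supported under $P_k\pi(\sum_se^w_{ss})$. These projections are pairwise orthogonal when $k$ has a fixed parity. For $i=0,1$, set
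\[
R_i^0=\bigoplus_{k\equiv i\ (2)}\ \bigoplus_w\theta_{k,w}(H_{k,w})\,,\qquad
R_i=R_i^0+\C1\,,\qquad r_i=\sum_{k\equiv i\ (2)}f_k(h)\,.
\]
Since $f_k(h)=\sum_w\theta_{k,w}(g_{k,w})$, we have $r_i\in R_i^0$. Condition (1) is clear, and (3) follows from (N1).

An element $x$ of $R_i$ commutes with the projections $P_k$ with $k\equiv i$, and it is a scalar on the complement of their sum. As $\|P_kh-(k/N)P_k\|\leq1/N$, we get $\|[x,h]\|\leq2\|x\|/N$. Since $[x,\varphi(y)]=[x,h]\pi(y)$, condition (2) follows.

For (4), note that $J(R_i)\subseteq R_i^0$, and that the algebra
\[
R_i^0/\big(J(R_i)+(\gm\cap R_i^0)\big)
\]
is commutative. If it were non-zero, some $H_{k,w}$ would have a character vanishing on $H_{k,w}\cap\gm$. A hereditary subalgebra of the simple algebra $C/\gm$ would then have a character. That subalgebra is itself simple, so it would be $\C$. But a simple unital algebra with a minimal projection is a matrix algebra, which is excluded.
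\end{proof}

The algebras $R_i$ may well have characters, coming from elementary subquotients of $C$. Condition (4) says that these are invisible in each simple quotient, although not uniformly so. The following form of Dini's theorem supplies as much uniformity as we need.

\begin{lem}\label{dini}
Let $C$ be unital, let $\delta>0$, and let $d\in C_+$ be such that $(\delta-d)_+$ is full. Let $(d_\nu)$ be a decreasing sequence in $C_+$ that tends to zero in norm in each simple quotient. Then $(\delta-d-d_\nu)_+$ is full for some $\nu$.
\end{lem}
\begin{proof}
Let $K_\nu$ be the closed ideal generated by $(\delta-d-d_\nu)_+$. Modulo $K_{\nu+1}$ we have $d+d_\nu\geq d+d_{\nu+1}\geq\delta$, so $K_\nu\subseteq K_{\nu+1}$. If all these ideals were proper, they would lie in a single maximal ideal $\gm$. Letting $\nu\to\infty$ we would get $d\geq\delta$ in $C/\gm$, against the hypothesis.
\end{proof}

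\begin{nota}
Given $n$, we put $m=4(n+1)^2$ and $c=(n+1)^{-3}$.
\end{nota}

\begin{prop}\label{onestep}
Let $C$ be unital, with $\dn C\leq n$ and no finite-dimensional representations. Let $\mathcal F\subset C$ be a finite set of contractions, let $\ep,\delta>0$, and let $d\in C_+$ be such that $(\delta-d)_+$ is full. Then there are contractions $z_1,\dots,z_m$ and a positive element $d'$ in $C$ such that:
\begin{enumerate}
\item $\|z_i^2\|<\ep$ and $\|[z_i,b]\|<\ep$ for all $i$ and all $b$ in $\mathcal F$;
\item $\sum_i(z_i^*z_i+z_iz_i^*)\geq c-\ep-d'$;
\item $(\delta-d-d')_+$ is full.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $0<\eta<\min\{1,\ep/(4m)\}$. By Lemma~\ref{RN}, there is an approximation $\sum_{j=0}^n\varphi_j\psi_j$ for which the positive contractions $h_j=\varphi_j\psi_j(1)$ satisfy $\|\sum_jh_j-1\|<\eta$ and
\begin{equation}\label{central}
\|\varphi_j\psi_j(b)-h_jb\|<\eta\,,\qquad\|\varphi_j\psi_j(b)-bh_j\|<\eta\qquad(b\in\mathcal F)\,.
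\end{equation}
Apply Lemma~\ref{commutant} to each $\varphi_j$, obtaining $R_{j,i}$ and $r_{j,i}$ for $i=0,1$. Let $(e_{j,i,\nu})_\nu$ be an increasing approximate unit of positive contractions for $J(R_{j,i})$, and put
\[
a_{j,i,\nu}=r_{j,i}^{1/2}e_{j,i,\nu}r_{j,i}^{1/2}\,,\qquad
d_\nu=\sum_{j,i}h_j(r_{j,i}-a_{j,i,\nu})h_j\,.
\]
The sequence $(d_\nu)$ is positive and decreasing. By Lemma~\ref{commutant}(4), it tends to zero in each simple quotient. Lemma~\ref{dini} gives an index $\nu$ such that $d'=d_\nu$ satisfies (3).

For each of the $2(n+1)$ pairs $(j,i)$, apply Lemma~\ref{cover} to $a_{j,i,\nu}\in J(R_{j,i})$. This yields $2(n+1)$ square-zero contractions $x$ in $R_{j,i}$, and to each of them we associate $z=h_jx$. There are $m$ such elements $z$ in total.

By Lemma~\ref{commutant}(2), $x$ commutes up to $\eta$ with $h_j$ and with $\varphi_j\psi_j(b)$, for $b$ in $\mathcal F$. Hence $\|z^2\|\leq\eta$. Together with~\eqref{central}, this also shows that consecutive terms in the list
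\[
h_jxb\,,\quad xh_jb\,,\quad x\,\varphi_j\psi_j(b)\,,\quad\varphi_j\psi_j(b)\,x\,,\quad bh_jx
\]
differ by at most $\eta$. This proves (1).

Finally, $zz^*=h_jxx^*h_j$ and $\|z^*z-h_jx^*xh_j\|\leq2\eta$. Since $r_{j,0}+r_{j,1}=\varphi_j(1)\geq h_j$, we obtain
\[
\sum_z(z^*z+zz^*)\geq\sum_{j,i}h_ja_{j,i,\nu}h_j-3m\eta\geq\sum_jh_j^3-d'-3m\eta\,.
\]
Any state takes a value at least $(1-\eta)/(n+1)$ on some $h_j$. By Jensen's inequality, $\sum_jh_j^3\geq(1-\eta)^3c\geq c-3\eta$. This gives (2).
\end{proof}

\section{Splitting full elements by averaging}

The elements $z_1,\dots,z_m$ just obtained need not commute with each other. Thus there is no evident way of combining them into one element that works in all quotients. We shall instead average many mutually commuting tuples. The vector of averages sweeps out a whole segment, and the square of the Euclidean norm cannot be nearly constant along a segment.

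\begin{lem}\label{average}
Let $P$ be a unital $C^*$-algebra. Let $w_{i,k}$, for $1\leq i\leq m$ and $1\leq k\leq L$, be square-zero contractions in $P$ such that the algebras $B_k=C^*(1,w_{1,k},\dots,w_{m,k})$ commute with each other. Suppose that
\[
T=\frac1L\sum_{i,k}(w_{i,k}^*w_{i,k}+w_{i,k}w_{i,k}^*)
\]
has norm at least $\kappa>0$. Put
\begin{equation}\label{Y}
M_i=\frac1L\sum_{k=1}^L(w_{i,k}+w_{i,k}^*)\,,\qquad Y=\sum_{i=1}^mM_i^2\,.
\end{equation}
Then $[0,\infty)$ contains an interval of length $(\kappa/m)^2$, all of whose points are within $2m/\sqrt L$ of $\spec(Y)$.
\end{lem}
\begin{proof}
We may assume that the algebras $B_k$ generate $P$. Passing to an irreducible representation in which $T$ keeps its norm can only decrease $\spec(Y)$, so we may also assume that $P$ acts irreducibly.

The algebras $B_k''$ are then commuting factors, so multiplication is injective on the algebraic tensor product of the $B_k$. As the spatial norm is the smallest $C^*$-norm, every product of states of the $B_k$ extends to a state of $P$ (see~\cite[IV.4.19 and IV.4.20]{Tak}).

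If $w$ is square-zero, then $(w+w^*)^2=w^*w+ww^*$ has norm $\|w\|^2$. Moreover, if $Q$ is the range projection of $w$, then $1-2Q$ conjugates $w+w^*$ to its negative. Thus $w+w^*$ has norm $\|w\|$, and both $\|w\|$ and $-\|w\|$ belong to its spectrum.

Since $\kappa\leq L^{-1}\sum_{i,k}\|w_{i,k}\|$, there is an index $i_0$ with $L^{-1}\sum_k\|w_{i_0,k}\|\geq\kappa/m$. Choose states $\rho_k^\pm$ on $B_k$ that take the values $\pm\|w_{i_0,k}\|$ at $w_{i_0,k}+w_{i_0,k}^*$. For $0\leq t\leq1$, define
\[
\omega_t=\bigotimes_{k=1}^L\big((1-t)\rho_k^-+t\rho_k^+\big)\,,\qquad x_i(t)=\omega_t(M_i)\in[-1,1]\,.
\]
The vector $x(t)=(x_1(t),\dots,x_m(t))$ is an affine function of $t$, and $|x(1)-x(0)|\geq2\kappa/m$.

The summands of $M_i$ are independent with respect to $\omega_t$, whence $\omega_t((M_i-x_i(t))^2)\leq1/L$. If $\xi$ is the GNS vector of $\omega_t$, it follows that
\[
\big\|(Y-|x(t)|^2)\xi\big\|\leq\sum_i\big\|(M_i+x_i(t))(M_i-x_i(t))\xi\big\|\leq\frac{2m}{\sqrt L}\,.
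\]
Hence $|x(t)|^2$ is within $2m/\sqrt L$ of $\spec(Y)$. By the parallelogram law,
\[
|x(0)|^2+|x(1)|^2-2|x(1/2)|^2=\tfrac12|x(1)-x(0)|^2\geq2(\kappa/m)^2\,.
\]
The values of $|x(t)|^2$ therefore fill an interval of length at least $(\kappa/m)^2$.
\end{proof}

The position of this interval depends on the representation, but its length does not. Periodic functions of $Y$ will therefore serve in all quotients at once.

\begin{theor}\label{split}
Let $C$ be a unital $C^*$-algebra with finite nuclear dimension and no finite-dimensional representations. Let $a\in C_+$ be full. Then, for every $K$, the algebra $\her(a)$ contains $K$ pairwise orthogonal positive elements that are full in $C$.
\end{theor}
\begin{proof}
Let $n=\dn C$, and put
\[
\delta=\kappa=c/2\,,\qquad\vartheta=(\kappa/m)^2/(2K)\,.
\]
Choose $L$ with $2m/\sqrt L<\vartheta/2$. For $1\leq l\leq K$, let $f_l\geq0$ be a continuous function on $[0,\infty)$ that is non-zero exactly on
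\[
U_l=\bigcup_{j\geq0}\big((jK+l-1)\vartheta,\,(jK+l)\vartheta\big)\,.
\]
These functions are pairwise orthogonal and vanish at $0$. Every interval of length $(\kappa/m)^2=2K\vartheta$ in $[0,\infty)$ contains the midpoint of a component of each $U_l$.

Choose $\ep_0>0$ with $(a-\ep_0)_+$ full. Put $g=\min\{a/\ep_0,1\}$ and $d_0=m(1-g^4)$. In each simple quotient the spectrum of $d_0$ contains $0$, so $(\delta-d_0)_+$ is full.

For each $\nu\geq1$, apply Proposition~\ref{onestep} $L$ times with $\ep=1/\nu$. At step $k$, let $d$ be the sum of $d_0$ and the previous error terms. Let $\mathcal F$ consist of $g$, the contractions previously obtained, and their adjoints. We get contractions $z_{i,k,\nu}$ and positive elements $d_{k,\nu}$ such that
\begin{equation}\label{errors}
\Big(\delta-d_0-\sum_{k=1}^Ld_{k,\nu}\Big)_+\ \text{ is full}\,.
\end{equation}
Define $Y_\nu$ by the formulas~\eqref{Y}, using the elements $gz_{i,k,\nu}g$ in place of $w_{i,k}$. Then $f_1(Y_\nu),\dots,f_K(Y_\nu)$ are pairwise orthogonal positive elements of $\her(a)$. We claim that, for some $\nu$, all of them are full.

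Suppose not. After passing to a subsequence, there are an index $l$ and maximal ideals $\gm_\nu$ with $f_l(Y_\nu)\in\gm_\nu$ for all $\nu$. Put
\[
P=\prod_\nu(C/\gm_\nu)\Big/\bigoplus_\nu(C/\gm_\nu)\,,
\]
and denote the images in $P$ of our sequences by $z_{i,k}$, $g$ and $Y$. Then $f_l(Y)=0$.

The $z_{i,k}$ are square-zero contractions that commute with $g$, and tuples with different $k$ generate commuting $C^*$-algebras. The elements $w_{i,k}=gz_{i,k}g$ are therefore square-zero contractions, and their tuples again generate commuting $C^*$-algebras. Set $T_k=\sum_i(z_{i,k}^*z_{i,k}+z_{i,k}z_{i,k}^*)$. As $0\leq T_k\leq m$, we have
\[
\sum_i(w_{i,k}^*w_{i,k}+w_{i,k}w_{i,k}^*)=g^4T_k\geq T_k-d_0\,.
\]
By~\eqref{errors}, there are states $\rho_\nu$ on $C/\gm_\nu$ with $\rho_\nu(d_0+\sum_kd_{k,\nu})<\delta$. Their limit along a free ultrafilter is a state $\rho$ on $P$. Proposition~\ref{onestep}(2) gives
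\[
\rho(T_k-d_0)\geq c-\delta=\kappa\qquad(1\leq k\leq L)\,.
\]
Hence Lemma~\ref{average} applies. It shows that $\spec(Y)$ comes closer than $\vartheta/2$ to the midpoint of a component of $U_l$. Thus $\spec(Y)$ meets $U_l$, which contradicts $f_l(Y)=0$.
\end{proof}

\section{The counterexamples}

In this section we bring the two halves of the paper together. The point of the next proposition is that the nuclear dimension appears in neither the remaining hypotheses nor the conclusion, except through its finiteness. This is what allows us to pass to local approximations.

\begin{prop}\label{finitedim}
Let $C$ be a unital $C^*$-algebra with finite nuclear dimension whose unit is properly infinite. Then $1\precsim a$ for every full positive element $a$.
\end{prop}
\begin{proof}
Let $n=\dn C$. Since $C$ has no finite-dimensional representations, Theorem~\ref{split} gives pairwise orthogonal full positive elements $y_0,\dots,y_n$ in $\her(a)$. Choose $k$ such that $1\precsim k\cdot y_j$ for all $j$. By proper infiniteness, $(k+1)\cdot1\precsim1\precsim k\cdot y_j$. Hence (N3) yields $1\precsim y_0+\dots+y_n\precsim a$.
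\end{proof}

\begin{theor}\label{tame}
Let $A$ be a $C^*$-algebra with locally finite nuclear dimension, and let $p$ in $A$ be a properly infinite projection. If $a\in A_+$ and $p$ belongs to the closed ideal generated by $a$, then $p\precsim a$.
\end{theor}
\begin{proof}
Write $p=\sum_{j=1}^Nx_j^*ax_j$, with $x_j=x_jp$ and $N\geq2$. Take isometries $s_1,\dots,s_N$ of $pAp$ with orthogonal ranges, and put $v=\sum_ja^{1/2}x_js_j^*$. Then $vv^*\in\her(a)$, so $v^*v\precsim a$. Also, $v^*v\in pAp$ and $\sum_js_j^*v^*vs_j=p$. By (N1), we may replace $A$ by $pAp$ and $a$ by $v^*v$. Thus we assume that
\[
p=1\,,\qquad s_i^*s_j=\delta_{ij}1\,,\qquad\sum_js_j^*as_j=1\,.
\]

Given $\ep>0$, there is a subalgebra $C$ of finite nuclear dimension that contains elements $t_j$ and $b\geq0$ with $\|t_j-s_j\|<\ep$ and $\|b-a\|<\ep$. By (N1), we may assume that $1\in C$.

If $\ep$ is small enough, then $\sum_jt_j^*(b-\ep)_+t_j$ is invertible, so $(b-\ep)_+$ is full in $C$. Moreover, the row $t=(t_1,t_2)$ has $t^*t$ invertible in $M_2(C)$. The entries of $t(t^*t)^{-1/2}$ are then isometries of $C$ with orthogonal ranges. Proposition~\ref{finitedim} now gives $1\precsim(b-\ep)_+\precsim a$.
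\end{proof}

\begin{corol}\label{dichotomy}
Let $A$ be a simple $C^*$-algebra with locally finite nuclear dimension. Then either all projections in all matrix algebras over $A$ are finite, or $A$ is purely infinite.
\end{corol}
\begin{proof}
Let $p$ in $M_k(A)$ be infinite. By simplicity, $p$ is properly infinite~\cite{Cun}. Theorem~\ref{tame}, applied to $M_k(A)$, gives $p\precsim a$ for every non-zero $a$ in $A_+$. Hence $\her(a)$ contains a projection equivalent to $p$, and this projection is infinite.
\end{proof}

We can now answer Question~\ref{question}.

\begin{theor}\label{main}
The following separable nuclear $C^*$-algebras do not have locally finite nuclear dimension.
\begin{enumerate}
\item The group algebra $C^*(\Z^3\wr\Gamma)$, for every countable amenable group $\Gamma$ containing a free monoid on two generators. This includes the finitely generated, torsion-free solvable group $\Z^3\wr BS(1,2)$.
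\item R\o rdam's simple algebra in the UCT class that contains an infinite projection and a non-zero finite projection~\cite[Theorem~6.10]{Ror2}.
\end{enumerate}
In particular, none of them is an inductive limit of $C^*$-algebras of finite nuclear dimension.
\end{theor}
\begin{proof}
(1) Take $p$ and $e$ in $M_r(W)$ as in Proposition~\ref{wild}, with $q=2$. The projection $p$ is properly infinite and lies in the ideal generated by $e$, but $p\not\precsim e$. By Theorem~\ref{tame}, $M_r(W)$ does not have locally finite nuclear dimension. Since $W$ is a quotient of $C^*(\Z^3\wr\Gamma)$, the conclusion follows from (N1).

(2) Every non-zero projection in a simple purely infinite algebra is infinite. Hence both alternatives in Corollary~\ref{dichotomy} fail.

The last assertion holds because finite nuclear dimension passes to the images of the terms of an inductive system.
\end{proof}

\section{Closing comments and open problems}

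We end with some remarks on the scope of these results.

Corollary~\ref{dichotomy} applies to every simple nuclear algebra that is infinite without being purely infinite. It therefore also covers the groupoid algebra of Keuppens and Mart\'{\i}nez~\cite{KM}, and the recent example of Ma and Zheng~\cite{MZ}, in which all non-zero projections are infinite. By contrast, the algebras in Theorem~\ref{main}(1) have a faithful trace. They are crossed products of commutative algebras, which always have locally finite nuclear dimension. The property is thus not preserved under crossed products by solvable groups.

Our counterexamples are either simple or stably finite, but not both. The argument needs a properly infinite projection in some quotient, so it gives no information on the following case.

\begin{probl}
Does every simple, separable, unital, stably finite, nuclear $C^*$-algebra have locally finite nuclear dimension?
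\end{probl}

The free monoid in $\Gamma$ is what turned the interval of Section~1 into a finite set of relations. Groups of subexponential growth have no paradoxical subsets, and for them our construction is not available. Its most basic instance is the following.

\begin{probl}
Does $C(X)\rtimes\Z$ have locally finite nuclear dimension for every homeomorphism of a compact metrizable space $X$?
\end{probl}

\begin{thebibliography}{99}

\bibitem{Arv} W. B. Arveson, \emph{Subalgebras of $C^*$-algebras}, Acta Math. \textbf{123} (1969), 141--224.

\bibitem{Cun} J. Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. \textbf{113} (1981), 181--197.

\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. \textbf{639} (2010), 107--119.

\bibitem{KMR} J. Kellerhals, N. Monod and M. R\o rdam, \emph{Non-supramenable groups acting on locally compact spaces}, Doc. Math. \textbf{18} (2013), 1597--1626.

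\bibitem{KM} D. Keuppens and D. Mart\'{\i}nez, \emph{A groupoid model for R\o rdam's finite-infinite $C^*$-algebra}, arXiv:2610.01543.

\bibitem{MZ} X. Ma and Y. Zheng, \emph{Infinite projections and failure of pure infiniteness in simple nuclear $C^*$-algebras}, arXiv:2611.21234.

\bibitem{NW} P. W. Ng and W. Winter, \emph{A note on subhomogeneous $C^*$-algebras}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{28} (2006), 91--96.

\bibitem{Oga} Y. Ogata, \emph{Approximating macroscopic observables in quantum spin systems with commuting matrices}, J. Funct. Anal. \textbf{264} (2013), 2005--2033.

\bibitem{OAI} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, September 2026, github.com/openai/math.

\bibitem{OPP} F. Ortus, E. Pardo and F. Perera, \emph{Simple Riesz groups of rank one having wild intervals}, arXiv:math/0405035.

\bibitem{RW} G. A. Raggio and R. F. Werner, \emph{Quantum statistical mechanics of general mean field systems}, Helv. Phys. Acta \textbf{62} (1989), 980--1003.

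\bibitem{Rob} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. \textbf{4} (2011), 65--71.

\bibitem{RT} L. Robert and A. Tikuisis, \emph{Nuclear dimension and $\mathcal Z$-stability of non-simple $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{369} (2017), 4631--4670.

\bibitem{Ror1} M. R\o rdam, \emph{Stability of $C^*$-algebras is not a stable property}, Doc. Math. \textbf{2} (1997), 375--386.

\bibitem{Ror2} M. R\o rdam, \emph{A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. \textbf{191} (2003), 109--142.

\bibitem{Tak} M. Takesaki, \emph{Theory of Operator Algebras I}, Springer, New York, 1979.

\bibitem{Thi} H. Thiel, \emph{Ranks of operators in simple $C^*$-algebras with stable rank one}, Comm. Math. Phys. \textbf{377} (2020), 37--76.

\bibitem{Vill} J. Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998), 110--116.

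\bibitem{Win} W. Winter, \emph{Nuclear dimension and $\mathcal Z$-stability of pure $C^*$-algebras}, Invent. Math. \textbf{187} (2012), 259--342.

\bibitem{WZ0} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009), 311--324.

\bibitem{WZ} W. Winter and J. Zacharias, \emph{The nuclear dimension of $C^*$-algebras}, Adv. Math. \textbf{224} (2010), 461--498.

\end{thebibliography}

\end{document}
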